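\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exams}[theo]{Examples}

\newcommand\id{\operatorname{id}}
\newcommand\cof{\operatorname{cof}}
\newcommand\colim{\operatorname{colim}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Add{\operatorname{Add}}
\newcommand\Filt{\operatorname{Filt}}
\newcommand\cc{\mathcal{C}}
\newcommand\ci{\mathcal{I}}
\newcommand\ck{\mathcal{K}}
\newcommand\cl{\mathcal{L}}
\newcommand\cp{\mathcal{P}}
\newcommand\crr{\mathcal{R}}
\newcommand\cs{\mathcal{S}}
\newcommand\cx{\mathcal{X}}
\newcommand\Q{\mathbb{Q}}


\begin{document}
\title{On minimal factorizations and Enochs' conjecture}
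\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
E. Enochs proved that a precovering class of modules closed under directed colimits is covering. His conjecture says that every covering class is closed under directed colimits. We study it in the setting of weak factorization systems, where covers become minimal factorizations. For cofibrantly generated systems in locally presentable additive categories we prove the conjecture in ZFC, by means of the fat small object argument. The full conjecture is shown to be false unless there is a proper class of measurable cardinals. In the constructible universe it already fails over the first Weyl algebra.
\end{abstract}

\maketitle

\section{Introduction}
The factorizations given by a weak factorization system are far from unique. Rosick\'y \cite{R}, extending Avil\'es and Brech \cite{AB}, restores uniqueness by saturation: under suitable assumptions, a sufficiently injective cellular object is determined by its size. The classical way to uniqueness is minimality, which yields injective hulls, projective covers and flat covers \cite{BEE} (see \cite{R1} for the passage to factorizations). Here uniqueness is automatic and the problem is existence. Enochs \cite{E} showed that precovers can be made minimal when the class in question is closed under directed colimits, and this remains true in any locally presentable category \cite{PR}. \emph{Enochs' conjecture} asserts that there is no other source of covers: every covering class of modules is closed under directed colimits (see \cite{GT}, Chapter 5).

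For projective modules, the conjecture is a part of Bass' Theorem P \cite{Ba}. Angeleri H\"ugel, \v Saroch and Trlifaj \cite{AST} verified it for left classes of cotorsion pairs whose right class is closed under directed colimits. \v Saroch \cite{S2} proved it for the classes $\Add(M)$, assuming that there are enough non-reflecting stationary sets, and in ZFC when $M$ is a direct sum of $\aleph_n$-generated modules. Bazzoni and \v Saroch \cite{BS} proved it for the classes $\Filt(\cs)$ when $\cs$ consists of $\aleph_n$-presented modules, and showed that it is consistent for all sets $\cs$. The classes $\Add(M)$ and $\Filt(\cs)$ consist, up to retracts, of cellular objects. Our first result (Theorem \ref{main}) proves the conjecture in ZFC for the cofibrant objects of \emph{any} cofibrantly generated weak factorization system in a locally presentable additive category. No set-theoretic hypothesis and no bound on the size of cells is needed. The theorem also characterizes the existence of minimal factorizations with an arbitrary given domain.

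Our second result (Theorem \ref{false}) is that the conjecture itself is not provable. If the measurable cardinals form a set, there is a weak factorization system on a module category in which every morphism has a minimal factorization, although cofibrant objects are not closed under directed colimits. If there are no measurable cardinals, this happens over the first Weyl algebra and over a five-dimensional algebra. Like the systems of embeddings of Boolean algebras and of Banach spaces discussed in \cite{R}, these systems are not cofibrantly generated. We do not know whether ZFC alone refutes the conjecture.

Sections 2 and 3 collect what we need about locally presentable categories and weak factorization systems. The general results are proved in Section 4 and applied to modules in Section 5. The trees used in Section 4 are a version of the tree modules of \cite{ST} and \cite{S1}, and the fat small object argument is due to Makkai, Rosick\'y and Vok\v r\'\i nek \cite{MRV}. The counterexample combines universal extensions with the slenderness arguments of Specker, S\k{a}siada and \L o\'s (see \cite{EM}, Chapter III).

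\section{Locally presentable categories}
We use the terminology of \cite{AR}. Classes of objects are assumed to be closed under isomorphisms. A chain is a diagram indexed by a non-zero ordinal, and it is \emph{smooth} if at each limit ordinal it is the colimit of the preceding part. For an object $U$ of a category $\ck$, we write $U\backslash\ck$ for the category of objects under $U$.

\begin{rem}\label{lp}
Let $\ck$ be locally presentable. The following facts can be found in \cite{AR}, Chapter 1.

(1) Given a set of objects, for all sufficiently large regular cardinals $\theta$ these objects are $\theta$-presentable and $\ck$ is locally $\theta$-presentable. A colimit of $\theta$-presentable objects over a scheme with less than $\theta$ morphisms is $\theta$-presentable.

(2) The category $U\backslash\ck$ is locally presentable, and its connected colimits are calculated in $\ck$.

(3) A class of objects closed under colimits of chains is closed under directed colimits.
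\end{rem}

\begin{defi}
Let $\cc$ be a class of objects of $\ck$. A morphism $p:Q\to L$ with $Q\in\cc$ is a $\cc$-\emph{precover} if every morphism from an object of $\cc$ to $L$ factorizes through $p$. It is a $\cc$-\emph{cover} if, in addition, every $t:Q\to Q$ with $pt=p$ is an isomorphism. The class $\cc$ is \emph{(pre)covering} if every object has a $\cc$-(pre)cover.
\end{defi}

\begin{rem}\label{covers}
(1) A covering class is closed under retracts. Indeed, the cover $p$ of a retract of an object of $\cc$ has a section $s$. Then $sp$ is an isomorphism, and so is $p$.

(2) In a locally presentable category, a precovering class closed under directed colimits is covering (\cite{E} for modules, \cite{PR} in general).

(3) Let $a:E\to Q$ and $b:Q\to E$ be morphisms of an additive category. If $1+ab$ is invertible then so is $1+ba$, with the inverse $1-b(1+ab)^{-1}a$.
\end{rem}

Our counterexample uses the following statement, familiar from Isbell's work \cite{I}.
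\begin{enumerate}
\item[(M)] There is an infinite cardinal $\lambda$ such that every $\lambda^+$-complete ultrafilter is principal.
\end{enumerate}
This says that the measurable cardinals form a set. If there are none, one can take $\lambda=\aleph_0$. In particular, this is so in the constructible universe.

\begin{lemma}\label{ideal}
Let $\lambda$ be as in {\rm (M)} and let $\ci$ be an ideal of subsets of a set $I$ closed under unions of $\lambda$ sets. Assume that there is no infinite family of pairwise disjoint sets outside $\ci$. Then $I\setminus G\in\ci$ for some finite set $G$.
\end{lemma}
\begin{proof}
We can assume that $I\notin\ci$. A countable antichain in $\cp(I)/\ci$ can be represented by pairwise disjoint sets. Hence this Boolean algebra has no infinite antichain, and so it is finite. Split $I$ into finitely many sets representing its atoms. For each such set $J$, the family $\{Z\subseteq I\mid J\setminus Z\in\ci\}$ is a $\lambda^+$-complete ultrafilter. Thus $J\setminus\{i_J\}\in\ci$ for some $i_J\in I$. Let $G$ consist of these points.
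\end{proof}

\section{Weak factorization systems}
For a class $\cx$ of morphisms, $\cx^\square$ and ${}^\square\cx$ are the classes of morphisms having the right and the left lifting property with respect to $\cx$. A pair $(\cl,\crr)$ is a \emph{weak factorization system} if $\crr=\cl^\square$, $\cl={}^\square\crr$, and each morphism can be written as $pl$ with $l\in\cl$ and $p\in\crr$. We call the members of $\cl$ \emph{cofibrations}. They are closed under pushouts and transfinite compositions, while $\crr$ is closed under products, pullbacks and retracts. An object $Q$ is \emph{cofibrant} if the morphism from the initial object to $Q$ is a cofibration. An object $E$ is \emph{injective} if the morphism from $E$ to the terminal object belongs to $\crr$.

\begin{nota}
An object $A$ of $U\backslash\ck$ is called \emph{cofibrant under} $U$ if its structure morphism $U\to A$ is a cofibration. The class of these objects is denoted by $\cl_U$.
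\end{nota}

\begin{defi}
A factorization $f=pl$ with $l\in\cl$ and $p\in\crr$ is \emph{minimal} if every endomorphism $t$ satisfying $tl=l$ and $pt=p$ is an isomorphism.
\end{defi}

\begin{rem}\label{minimal}
By the lifting property, any factorization $f=pl$ of $f:U\to L$ with $l\in\cl$ and $p\in\crr$ gives an $\cl_U$-precover of $f$ in $U\backslash\ck$. A minimal factorization gives a cover, so it is unique up to isomorphism. Conversely, a cover is a retract of any precover and therefore belongs to $\crr$. Hence $f$ has a minimal factorization if and only if it has an $\cl_U$-cover. For $U$ initial, these are the covers by cofibrant objects.
\end{rem}

\begin{lemma}\label{additive}
Let $(\cl,\crr)$ be a weak factorization system in an additive category with kernels, and let $i:A\to B$ be a morphism of $U\backslash\ck$ with $B\in\cl_U$. Assume that every morphism of $\ck$ from $A$ to an injective object factorizes through $i$. Then $i$ is a cofibration.
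\end{lemma}
\begin{proof}
Let $u:U\to A$ be the structure morphism. Consider $p:Y\to Y'$ in $\crr$ and morphisms $f:A\to Y$ and $g:B\to Y'$ with $pf=gi$. Since $iu$ is a cofibration, there is $d:B\to Y$ with $pd=g$. Let $k:W\to Y$ be the kernel of $p$. The object $W$ is injective because $W\to0$ is a pullback of $p$. We have $p(f-di)=0$, so $f-di=kh$ for some $h:A\to W$. By assumption, $h=h'i$ for some $h':B\to W$. Then $d+kh'$ is the required diagonal.
\end{proof}

Now let $\cx$ be a set of morphisms of a locally presentable category. A morphism is $\cx$-\emph{cellular} if it is a transfinite composition of pushouts of members of $\cx$. Let $\cof(\cx)$ consist of the morphisms $U\to Q$ which are retracts, in $U\backslash\ck$, of $\cx$-cellular morphisms. Then $(\cof(\cx),\cx^\square)$ is a weak factorization system (see \cite{B}). Such systems are called \emph{cofibrantly generated}.

\begin{exams}\label{classes}
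Let $\ck$ be the category of modules over a ring $R$.

(1) For $\cx=\{0\to M\}$, the cofibrant objects form the class $\Add(M)$ of direct summands of direct sums of copies of $M$.

(2) Let $\cs$ be a set of modules. For each $S\in\cs$ choose an exact sequence $0\to N_S\to P_S\to S\to0$ with $P_S$ projective, and let $\cx$ consist of the inclusions $N_S\to P_S$. The pushouts of $N_S\to P_S$ are exactly the monomorphisms with cokernel $S$. So the cellular objects form the class $\Filt(\cs)$ of $\cs$-filtered modules, and the cofibrant objects are their direct summands.

(3) The left class of the cotorsion pair generated by a set $\cs$ consists of the direct summands of modules from $\Filt(\cs\cup\{R\})$ (see \cite{ET} or \cite{GT}, Chapter 6). It is therefore covered by (2).
\end{exams}

\begin{rem}\label{fat}
We use the fat small object argument in the following form (\cite{MRV} 4.5, 4.11 and 4.15). Let $\theta$ be an uncountable regular cardinal, $\ck$ a locally $\theta$-presentable category and $\cx$ a set of morphisms between $\theta$-presentable objects. Let $U\to Q$ be $\cx$-cellular with $U$ $\theta$-presentable. Then $Q$ is a $\theta$-directed colimit of $\theta$-presentable objects such that all components of the colimit cocone are $\cx$-cellular.
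\end{rem}

\begin{lemma}\label{extend}
Let $\theta$, $\ck$ and $\cx$ be as in \ref{fat}, and let $U\to Q$ be in $\cof(\cx)$ with $U$ $\theta$-presentable. Let $(w_{HH'}:L_H\to L_{H'})$ be a $\theta$-directed diagram with a colimit cocone $w_H:L_H\to L$. Assume that it has a least index $0$ and that $L_0$ is $\theta$-presentable. Let $g:L_0\to Q$ and $p:Q\to L$ satisfy $pg=w_0$.

Then there is an index $H$ such that, for every injective $E$ and every $c:L_H\to E$, there exists $b:Q\to E$ with $bg=cw_{0H}$.
\end{lemma}
\begin{proof}
There are an $\cx$-cellular morphism $U\to Q'$ and morphisms $m:Q\to Q'$ and $r:Q'\to Q$ with $rm=\id_Q$. By \ref{fat}, $mg=ng'$ where $g':L_0\to P$, the object $P$ is $\theta$-presentable and $n:P\to Q'$ is $\cx$-cellular. Thus $prn=w_Hh$ for some $H$ and some $h:P\to L_H$. We have $w_Hhg'=pg=w_Hw_{0H}$. Since $L_0$ is $\theta$-presentable, we can increase $H$ so that $hg'=w_{0H}$.

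Given $c:L_H\to E$ with $E$ injective, choose $b':Q'\to E$ with $b'n=ch$ and put $b=b'm$. Then $bg=b'ng'=chg'=cw_{0H}$.
\end{proof}

\section{Minimal factorizations}
In \ref{union} and \ref{main}, $\ck$ is a locally presentable additive category, $\cx$ is a set of morphisms, $(\cl,\crr)=(\cof(\cx),\cx^\square)$ and $U$ is an object of $\ck$. The case relevant to Enochs' conjecture is $U=0$.

\begin{propo}\label{union}
Assume that every morphism with domain $U$ has a minimal factorization. Let $\kappa$ be an infinite regular cardinal, $(a_{\alpha\beta}:A_\alpha\to A_\beta)_{\alpha\leq\beta\leq\kappa}$ a smooth chain in $U\backslash\ck$, and $i:A_\kappa\to B$ a morphism of $U\backslash\ck$ with $B\in\cl_U$. Assume that, for every $\alpha<\kappa$, $A_\alpha\in\cl_U$ and $i_\alpha=ia_{\alpha\kappa}$ is a cofibration. Then $A_\kappa\in\cl_U$ and $i$ is a cofibration.
\end{propo}
\begin{proof}
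Let $\alpha\leq\beta<\kappa$. Any morphism from $A_\alpha$ to an injective object factorizes through $i_\alpha=i_\beta a_{\alpha\beta}$. So $a_{\alpha\beta}$ is a cofibration by \ref{additive}. Since the chain is smooth, $A_\kappa\in\cl_U$. Choose a cofibration $e:A_\kappa\to E$ with $E$ injective. Every morphism from $A_\kappa$ to an injective object factorizes through $e$. By \ref{additive}, it remains to show that $e$ factorizes through $i$.

Take a strong limit cardinal $\lambda>\kappa$ of cofinality $\kappa$ and put $\theta=\lambda^+$. We choose $\lambda$ so large that $\ck$ is locally $\theta$-presentable and that $U$, all $A_\alpha$, and the domains and codomains of members of $\cx$ are $\theta$-presentable. Let $T$ be the tree of functions $t:\alpha\to\lambda$ with $\alpha<\kappa$, and write $|t|=\alpha$ for the length of $t$. Functions $\kappa\to\lambda$ will be called branches. Each $t\in T$ is bounded in $\lambda$, so $T$ has cardinality $\lambda$. By K\"onig's theorem, there are more than $\lambda$ branches.

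For a set $H$ of branches, order $T\cup H$ by extension and consider the following diagram on this poset. It sends $t\in T$ to $A_{|t|}$ and $\eta\in H$ to $B$, and it sends $t\subseteq t'$ to $a_{|t||t'|}$ and $t\subseteq\eta$ to $i_{|t|}$. Let $L_H$ be its colimit. The poset has a least element, so $L_H$ is also the colimit in $U\backslash\ck$. Let $L$ be the colimit corresponding to the set of all branches, with components $v_t:A_{|t|}\to L$ and $v_\eta:B\to L$. Then $L$ is the $\theta$-directed colimit of the objects $L_H$ with $|H|\leq\lambda$, and $L_\emptyset$ is $\theta$-presentable. We denote the canonical morphisms by $w_{\emptyset H}:L_\emptyset\to L_H$ and $w_H:L_H\to L$.

Let $U\xrightarrow{\,l\,}Q\xrightarrow{\,p\,}L$ be a minimal factorization of the structure morphism of $L$. By recursion on $|t|$, choose compatible morphisms $g_t:A_{|t|}\to Q$ under $U$ with $pg_t=v_t$. At the root we use $A_0\in\cl_U$, at successor lengths we use that $a_{\alpha,\alpha+1}$ is a cofibration, and at limit lengths we use smoothness. This gives $g:L_\emptyset\to Q$ under $U$ with $pg=w_\emptyset$. Let $H$, with $|H|\leq\lambda$, be provided by \ref{extend}, and fix a branch $\eta\notin H$. The nodes $\eta\restriction\alpha$, $\alpha<\kappa$, induce a morphism $j:A_\kappa\to L_\emptyset$ under $U$ such that $w_\emptyset j=v_\eta i$.

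We are going to define $c:L_H\to E$ with $cw_{\emptyset H}j=e$. For each $\alpha<\kappa$, the morphism $i_\alpha$ is a cofibration, so there is $e_\alpha:B\to E$ with $e_\alpha i_\alpha=ea_{\alpha\kappa}$. If $t\in T\cup H$ is not an initial segment of $\eta$, let $\alpha(t)$ be the first place where $t$ and $\eta$ differ. This is defined for all $t\in H$ because $\eta\notin H$. Put
$$
c_t=
\begin{cases}
ea_{|t|\kappa} & \text{if $t\in T$ and $t\subseteq\eta$},\\
e_{\alpha(t)}i_{|t|} & \text{if $t\in T$ and $t\not\subseteq\eta$},\\
e_{\alpha(t)} & \text{if $t\in H$}.
\end{cases}
$$
We check that this is a cocone. Let $t\subsetneq t'$. If $t'\subseteq\eta$, compatibility is clear. If $t\not\subseteq\eta$, it follows from $\alpha(t)=\alpha(t')$. In the remaining case $|t|\leq\alpha=\alpha(t')$, and
$$
e_\alpha i_{|t|}=e_\alpha i_\alpha a_{|t|\alpha}=ea_{|t|\kappa}=c_t.
$$
The induced morphism $c$ satisfies $cw_{\emptyset H}j=e$. By the choice of $H$, there is $b:Q\to E$ with
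$$
bgj=e.
$$

Since $B\in\cl_U$, there is $s:B\to Q$ under $U$ with $ps=v_\eta$. Put
$$
a=si-gj:A_\kappa\to Q.
$$
Then $pa=v_\eta i-w_\emptyset j=0$. If $u:U\to A_\kappa$ is the structure morphism, then $siu=l=gju$ and thus $au=0$. The lifting property of $e$ with respect to $p$ yields $a':E\to Q$ with $a'e=a$ and $pa'=0$. Consequently,
$$
p(1+a'b)=p\qquad\text{and}\qquad(1+a'b)l=l+a'bgju=l+au=l.
$$
By minimality, $1+a'b$ is invertible. Hence $1+ba'$ is invertible by \ref{covers}(3). Finally,
$$
bsi=bgj+ba=(1+ba')e,
$$
so $e=(1+ba')^{-1}bsi$ factorizes through $i$.
\end{proof}

\begin{theo}\label{main}
Let $(\cl,\crr)$ be a cofibrantly generated weak factorization system in a locally presentable additive category $\ck$, and let $U$ be an object of $\ck$. Then every morphism with domain $U$ has a minimal factorization if and only if $\cl_U$ is closed under directed colimits in $U\backslash\ck$.
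\end{theo}
\begin{proof}
Sufficiency follows from \ref{minimal} and \ref{covers}(2), applied in $U\backslash\ck$. Assume that the minimal factorizations exist. By \ref{lp}(3), it suffices to consider a chain $(f_{\alpha\beta}:M_\alpha\to M_\beta)_{\alpha\leq\beta<\delta}$ in $U\backslash\ck$, where $\delta$ is a limit ordinal and all $M_\alpha$ belong to $\cl_U$.

Let $B$ be the coproduct of the objects $M_\alpha$ in $U\backslash\ck$, with injections $m_\alpha$. Let $B_\beta$ be the coproduct of those with $\alpha\geq\beta$. All these coproducts belong to $\cl_U$. Let $q_\alpha:M_\alpha\to C_\alpha$ be the cokernel of $U\to M_\alpha$. The object $C_\alpha$ is cofibrant because $0\to C_\alpha$ is a pushout of $U\to M_\alpha$. For $\alpha<\beta$, the morphism $m_\alpha-m_\beta f_{\alpha\beta}$ vanishes on $U$, so it equals $r_{\alpha\beta}q_\alpha$ for a unique $r_{\alpha\beta}:C_\alpha\to B$. Put $N_\beta=\bigoplus_{\alpha<\beta}C_\alpha$ and let $r_\beta:N_\beta\to B$ have the components $r_{\alpha\beta}$.

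A morphism $B\to Z$ in $\ck$ is a family of morphisms $h_\alpha:M_\alpha\to Z$ agreeing on $U$. Giving such a family amounts to giving $(h_\alpha)_{\alpha\geq\beta}$ together with the differences $h_\alpha-h_\beta f_{\alpha\beta}$ for $\alpha<\beta$, and these can be arbitrary morphisms vanishing on $U$. Therefore
$$
B\cong B_\beta\oplus N_\beta,
$$
with $r_\beta$ as the second injection. For $\alpha<\beta<\gamma$ we have
$$
m_\alpha-m_\beta f_{\alpha\beta}=(m_\alpha-m_\gamma f_{\alpha\gamma})-(m_\beta-m_\gamma f_{\beta\gamma})f_{\alpha\beta}.
$$
Hence $r_\beta$ factorizes through the monomorphism $r_\gamma$, and the objects $N_\beta$ form a chain over $B$. Let $N$ be its colimit and $r:N\to B$ the induced morphism. A morphism $B\to Z$ vanishes on $N$ exactly when its components form a cocone on $(M_\alpha)$. So the cokernel of $r$ is $\colim M_\alpha$.

Define a smooth chain $(A_\beta)_{\beta\leq\delta}$ in $U\backslash\ck$ by $A_0=U$ and $A_{\beta+1}=U\oplus N_\beta$, taking colimits at limit ordinals. Let $i_\beta:A_\beta\to B$ be induced by $U\to B$ and the morphisms $r_\gamma$. We claim that $A_\beta\in\cl_U$ and $i_\beta$ is a cofibration for all $\beta\leq\delta$. This is clear for $\beta=0$. It holds at successors because $N_\beta$ is cofibrant and $i_{\beta+1}$ is the direct sum of the cofibration $U\to B_\beta$ and $\id_{N_\beta}$. At a limit ordinal $\beta$, restrict the chain to a closed cofinal subset of $\beta$ whose order type is the cofinality of $\beta$. Then apply the induction hypothesis and \ref{union}.

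Thus $i_\delta:U\oplus N\to B$ is a cofibration. Its pushout along the projection $U\oplus N\to U$ is the morphism $U\to\colim M_\alpha$, which is therefore a cofibration as well.
\end{proof}

We now show that cofibrant generation cannot be omitted. Let $k$ be a field and $R$ a $k$-algebra.

\begin{defi}\label{slender}
An exact sequence of $R$-modules
$$
0\to K\to C\xrightarrow{\ \pi\ }M\to0
$$
will be called \emph{slender} if, for every set $I$,
\begin{enumerate}
\item[(S1)] the projections $\pi_i:K^I\to K$, $i\in I$, form a basis of the vector space $\Hom_R(K^I,K)$,
\item[(S2)] $\Hom_R(K^I,M)=0$.
\end{enumerate}
\end{defi}

\begin{theo}\label{exist}
Given a slender sequence, put $\cl={}^\square\{\pi\}$ and $\crr=\cl^\square$. Then $(\cl,\crr)$ is a weak factorization system in which every morphism has a minimal factorization. Its cofibrant objects are the modules $Q$ such that every morphism $Q\to M$ factorizes through $\pi$.
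\end{theo}
\begin{proof}
We have $\cl={}^\square\crr$, and the description of cofibrant objects is immediate. It remains to find a minimal factorization of a morphism $f:X\to Y$.

Let $V$ be the vector space of pairs $(u,v)$, where $u:X\to C$ and $v:Y\to M$ satisfy $\pi u=vf$. Let $W$ be the subspace of the pairs $(df,\pi d)$ with $d:Y\to C$. Choose pairs $(u_i,v_i)$, $i\in I$, representing a basis of $V/W$. Let $p:Z\to Y$ be the pullback of $\pi^I:C^I\to M^I$ along $(v_i):Y\to M^I$. Then $p\in\crr$, and $p$ is surjective with kernel $K^I$. The components $z_i:Z\to C$ satisfy $\pi z_i=v_ip$, and $z_i$ restricts to $\pi_i$ on $K^I$. There is a unique $l:X\to Z$ with $pl=f$ and $z_il=u_i$ for all $i$.

We check that $l\in\cl$. Let $u:X\to C$ and $w:Z\to M$ satisfy $\pi u=wl$. By (S2), $w$ vanishes on $K^I$, so $w=vp$ for some $v:Y\to M$. Then $(u,v)\in V$ and thus
$$
(u,v)=(df,\pi d)+\sum_i c_i(u_i,v_i)
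$$
for some $d:Y\to C$ and scalars $c_i$, almost all zero. The morphism $dp+\sum_ic_iz_i$ is a diagonal.

Now let $t:Z\to Z$ satisfy $tl=l$ and $pt=p$. Then $t$ restricts to an endomorphism $t_0$ of $K^I$. Fix $i\in I$. By (S1), $\pi_it_0=\sum_jc_j\pi_j$ with almost all $c_j$ zero. The morphism $z_it-\sum_jc_jz_j$ vanishes on $K^I$, so it equals $dp$ for some $d:Y\to C$. Composing with $l$ and with $\pi$, and using that $p$ is surjective, we get
$$
(u_i,v_i)-\sum_jc_j(u_j,v_j)=(df,\pi d)\in W.
$$
By linear independence, $c_i=1$ and $c_j=0$ for $j\neq i$. So $\pi_it_0=\pi_i$ for every $i$, which means that $t_0$ is the identity. As $t$ also induces the identity on $Y$, it is an isomorphism.
\end{proof}

The next lemma supplies modules satisfying (S1).

\begin{lemma}\label{brick}
Let $\lambda$ be as in {\rm (M)}, let $k$ be the two-element field, $K$ a vector space of dimension $\lambda$ over $k$, and $\Lambda=\End_k(K)$. Then the $\Lambda$-module $K$ satisfies {\rm (S1)}.
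\end{lemma}
\begin{proof}
The projections are clearly linearly independent. Let $h:K^I\to K$ be $\Lambda$-linear. Fix a basis $(e_\alpha)_{\alpha<\lambda}$ of $K$. For $Z\subseteq I$, let $y_Z\in K^I$ be equal to $e_0$ on $Z$ and to $0$ elsewhere. For each linear functional $\ell$ on $K$, the map $h$ commutes with the endomorphism $x\mapsto\ell(x)e_0$. It follows that $h(y_Z)=\mu(Z)e_0$ for some $\mu(Z)\in k$, and that
\begin{equation}\label{mu}
\ell(h(y))=\mu(\{i\in I\mid\ell(y_i)=1\})\qquad\text{for all $y\in K^I$ and all $\ell$}.
\end{equation}

Let $Z_\alpha$, $\alpha<\lambda$, be pairwise disjoint, possibly empty, subsets of $I$. Let $y$ be equal to $e_\alpha$ on $Z_\alpha$ and to $0$ outside these sets. We have $h(y)=\sum_{\alpha\in F}e_\alpha$ for a finite set $F$. Applying \eqref{mu} to the coordinate functionals, we see that $\mu(Z_\alpha)=1$ exactly for $\alpha\in F$. Applying it to the functional equal to $1$ on all $e_\alpha$, we get
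$$
\mu\Big(\bigcup_{\alpha<\lambda} Z_\alpha\Big)=\sum_{\alpha<\lambda}\mu(Z_\alpha).
$$

Let $\ci$ consist of the sets on all of whose subsets $\mu$ vanishes. By the last paragraph, $\ci$ is an ideal satisfying the assumptions of \ref{ideal}. So $I\setminus G\in\ci$ for a finite set $G$, and $\mu(Z)=\sum_{i\in Z\cap G}\mu(\{i\})$ for all $Z$. By \eqref{mu}, $h=\sum_{i\in G}\mu(\{i\})\pi_i$.
\end{proof}

\section{Applications}
We begin with the positive consequences, which hold in ZFC.

\begin{coro}\label{cofibrant}
The cofibrant objects of a cofibrantly generated weak factorization system in a locally presentable additive category form a covering class if and only if they are closed under directed colimits.
\end{coro}
\begin{proof}
Apply \ref{minimal} and \ref{main} with $U=0$.
\end{proof}

\begin{coro}\label{modules}
Let $R$ be a ring and let $\cc$ be one of the following classes of $R$-modules:
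\begin{enumerate}
\item $\Add(M)$ for a module $M$,
\item $\Filt(\cs)$ for a set $\cs$ of modules,
\item the left class of a cotorsion pair generated by a set.
\end{enumerate}
If $\cc$ is covering then it is closed under directed colimits.
\end{coro}
\begin{proof}
By \ref{covers}(1), $\cc$ is closed under direct summands. So it is the class of cofibrant objects of one of the systems from \ref{classes}, and \ref{cofibrant} applies.
\end{proof}

This removes the additional assumptions from the results of \cite{S2} and \cite{BS} quoted in the introduction.

\begin{theo}\label{false}
Assume that the measurable cardinals form a set. Then there are a ring $R$ and a weak factorization system on the category of $R$-modules such that every morphism has a minimal factorization and the cofibrant objects are not closed under directed colimits.

In particular, there is a covering class of $R$-modules which contains all projective modules and is not closed under directed colimits. Thus Enochs' conjecture implies the existence of a proper class of measurable cardinals.
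\end{theo}
\begin{proof}
Take $k$, $K$ and $\Lambda$ from \ref{brick} and put
$$
R=\begin{pmatrix}\Lambda&K\\0&k\end{pmatrix}.
$$
A left $R$-module is a triple $(V,Y,\varphi)$, where $V$ is a vector space, $Y$ is a $\Lambda$-module and $\varphi:K\otimes_kV\to Y$ is $\Lambda$-linear. Consider the exact sequence
$$
0\to(0,K,0)\to(k,K,\id)\xrightarrow{\ \pi\ }(k,0,0)\to0.
$$
The $I$-th power of its first term is $(0,K^I,0)$. So (S1) follows from \ref{brick}, and (S2) is evident. By \ref{exist} and \ref{minimal}, we get a weak factorization system with minimal factorizations whose cofibrant objects form a covering class. This class contains the projective modules because $\pi$ is surjective.

Morphisms $(V,Y,\varphi)\to(k,0,0)$ are the linear functionals $\ell:V\to k$. Such a morphism factorizes through $\pi$ exactly when $\id_K\otimes\ell=h\varphi$ for some $\Lambda$-linear $h:Y\to K$. Let $\varphi_n:K^n\to K^\omega$ be the inclusion of the first $n$ coordinates. It is a split monomorphism, so $Q_n=(k^n,K^\omega,\varphi_n)$ is cofibrant. The modules $Q_n$ form a chain whose colimit is $(k^{(\omega)},K^\omega,\varphi)$, where $\varphi:K^{(\omega)}\to K^\omega$ is the inclusion of the direct sum.

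Let $\ell:k^{(\omega)}\to k$ be the sum of coordinates. If $\id_K\otimes\ell=h\varphi$ then $h:K^\omega\to K$ is the identity on each factor. But \ref{brick} shows that $h$ vanishes on almost all factors. Hence the colimit is not cofibrant.
\end{proof}

\begin{exams}\label{weyl}
Assume that there are no measurable cardinals. Then the ring in \ref{false} can be chosen to be quite small.

(1) Let $R=\Q\langle x,\partial\rangle/(\partial x-x\partial-1)$ be the first Weyl algebra, a countable hereditary noetherian domain. Let $K=\Q[x]$ with its usual action. Let $M=R[x^{-1}]$ be the ring of differential operators with Laurent polynomial coefficients, regarded as a left $R$-module. It is the union of the chain of free modules $Rx^{-n}$. The module $K$ is generated by $1$, and $\partial\cdot1=0$. Since $M$ is a domain, we get $\Hom_R(K,M)=0$. Since $\partial$ kills only the constants in $K$, we get $\End_R(K)=\Q$.

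Let $N$ be $K$ or $M$ and put $q=x-1$. Then $N$ is countable, multiplication by $q$ is injective on $N$, and $\bigcap_nq^nN=0$. We show that every homomorphism $h:K^I\to N$ factorizes through a finite product. Let $\ci$ be the ideal of those $Z\subseteq I$ for which $h$ vanishes on $K^Z$.

Let $Z_m$, $m<\omega$, be pairwise disjoint subsets of $I$. We claim that $\bigcup_{j\geq m}Z_j\in\ci$ for some $m$. If not, choose $y_m\in K^I$ supported on $\bigcup_{j\geq m}Z_j$ with $h(y_m)\neq0$. Choose $n_0<n_1<\dots$ such that $q^{n_m}h(y_m)\notin q^{n_{m+1}}N$. For $F\subseteq\omega$, the sum $y_F=\sum_{m\in F}q^{n_m}y_m$ is finite in each coordinate. If $m$ is the least element of the symmetric difference of $F$ and $F'$, then
$$
h(y_F)-h(y_{F'})\equiv\pm q^{n_m}h(y_m)\not\equiv0\pmod{q^{n_{m+1}}N}.
$$
So $h$ takes uncountably many values, which is impossible. This proves the claim. It follows that $\ci$ satisfies the assumptions of \ref{ideal} with $\lambda=\aleph_0$, and $h$ factorizes through a finite product. Together with the first paragraph, this gives (S1) and (S2).

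The module $M$ has a free resolution with generators $e_n=x^{-n}$ and relations $e_n-xe_{n+1}$. Take the pushout of this resolution along the morphism sending every relation to $1\in K$. We get a slender sequence $0\to K\to C\to M\to0$. A splitting would provide polynomials $f_n$ with $f_n-xf_{n+1}=1$ for all $n$. Then $f_0\equiv1+x+\dots+x^{n-1}\pmod{x^n}$ for all $n$, which is impossible. So the covering class given by \ref{exist} contains all free modules but not their directed colimit $M$.

(2) Send a module $N$ over the Weyl algebra to the representation $(N,N;\id,x,\partial)$ of the quiver with two vertices and three parallel arrows. This is a full exact embedding preserving products and directed colimits. So the image of the sequence from (1) is slender and does not split. By fullness, the images of the modules $Rx^{-n}$ are cofibrant, while their colimit is not. Hence Enochs' conjecture fails over the path algebra of this quiver, which has dimension five over $\Q$.
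\end{exams}

\begin{rem}
(1) By \ref{cofibrant}, the covering classes from \ref{false} and \ref{weyl} are not the classes of cofibrant objects of any cofibrantly generated system. On the other hand, each of our systems is determined by a single morphism on the right. So \ref{main} fails if generation by a set is moved from the left class to the right one.

(2) Condition (S1) cannot hold if there is a measurable cardinal $\kappa>|K|$, because the limit along a non-principal $\kappa$-complete ultrafilter on $\kappa$ is a homomorphism $K^\kappa\to K$ outside the span of the projections. We do not know whether Enochs' conjecture is consistent relative to large cardinals. Nor do we know whether it can fail for abelian groups, or for the left class of a cotorsion pair which is not generated by a set.
\end{rem}

\end{document}
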